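# The real sum–product exponent is at least 1.345

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finite set $A\subset\mathbb R$ satisfies $\max\{|A+A|,|AA|\}\ge |A|^{4/3+32/2709-o(1)}$, and that the same holds with $A/A$ in place of $AA$. The exponent is $1.34514\ldots$, compared with the previous record $135/101=1.33663\ldots$. The proof uses only the Szemerédi–Trotter theorem and basic properties of Shannon entropy.

## 1. Introduction

The sum–product problem of Erdős and Szemerédi [5] asks for lower bounds on $\max\{|A+A|,|AA|\}$. For finite $A\subset\mathbb R$, the bound $|A|^{4/3+c-o(1)}$ has been obtained with the following values of $c$.

| Source | $c$ | $4/3+c$ (truncated) |
|---|---|---|
| Solymosi [14] | $0$ | 1.33333 |
| Konyagin–Shkredov [7] | $1/20598$ | 1.33338 |
| Konyagin–Shkredov [8] | $5/9813$ | 1.33384 |
| Rudnev–Shkredov–Stevens [11] | $1/1509$ | 1.33399 |
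| Shakan [13] | $5/5277$ | 1.33428 |
| Rudnev–Stevens [12] | $2/1167$ | 1.33504 |
| Bloom [1] | $2/951$ | 1.33543 |
| Cushman [3] | $10/4407$ | 1.33560 |
| Zhang–Wang–Zeng [17] | $1/303$ | 1.33663 |
| **This paper** | $\mathbf{32/2709}$ | **1.34514** |

To our knowledge, [17] (September 2026) is the best previous result. In the other direction, Bloom, Sawin, Schildkraut and Zhelezov [2] showed that the true exponent over $\mathbb R$ is less than $2$.

**Theorem 1.** There is an absolute constant $C$ with the following property. Let $A\subset\mathbb R$ be finite with $|A|\ge2$, and let $\Pi$ be either $AA$ or $A/A$. Then
$$|A+A|^{1596}\,|\Pi|^{1113}\gg \frac{|A|^{3644}}{(\log|A|)^{C}}.$$
In particular,
$$\max\{|A+A|,|\Pi|\}\gg \frac{|A|^{\frac43+\frac{32}{2709}}}{(\log |A|)^{C}}.$$

The gain over $4/3$ is more than 3.5 times that of [17], and more than 23 times that of [8].

### Method and credit

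We start, as in [7, 8, 12], from Solymosi's ordering of the slopes of $A\times A$. Konyagin and Shkredov grouped consecutive slopes into blocks. They showed that if Solymosi's bound is nearly sharp, then the fibres $P=A\cap\lambda^{-1}A$ have additive structure, and hence have large product sets. Rudnev and Stevens sharpened this step.

Earlier proofs go on to deduce a third-energy bound for $A$, or a subset of it, and finish with a general sumset inequality. We replace that part of the argument by two ingredients.

1. We apply the Szemerédi–Trotter theorem directly to the ratios occurring in the additive relations inside a block. This shows that multiplication by $P$ expands every set of size much less than $|P|^3$ (Lemma 4(b)).
2. An entropy inequality (Lemma 6) shows that if the product of two fibres nearly fills $AA$, then multiplication by $P$ barely expands $AA$. It is related to the Katz–Koester inclusion [6], and is proved using conditionally independent trials, as in Tao [16].

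At the exponent $4/3$ one has $|P|\approx|A|^{2/3}$ and $|AA|\approx|P|^2$, so these two statements are incompatible by a wide margin. We also improve the energy estimate for the fibres by treating a whole block at once (Lemma 4(a)).

### Conventions

Passing to the larger of the positive parts of $A$ and $-A$, we may assume that $A\subset(0,\infty)$. We may also assume that $N=|A|$ is large. Put $Q=A+A$. Logarithms are to base 2.

We write

- $X\ll Y$ if $X=O(Y)$;
- $X\lesssim Y$ if $X\le(\log N)^{O(1)}Y$;
- $X\preceq Y$ if $X\le Y+O(\log\log N)$.

All implied constants are absolute.

Random variables take finitely many values. We write $H$ for entropy and $I$ for mutual information. We use the chain rule, data processing, the fact that conditioning does not increase entropy, and the bounds
$$-\log\sum_x\mathbb P(X=x)^2\le H(X)\le\log|\operatorname{supp}X|.$$
The sum on the left is the *collision probability* of $X$. We also use Gibbs' inequality: $H(X)\le\mathbb E\log(1/\nu(X))$ for every probability measure $\nu$.

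## 2. Two incidence lemmas

The Szemerédi–Trotter theorem [15] states that $u$ points and $v$ lines in $\mathbb R^2$ have $O((uv)^{2/3}+u+v)$ incidences.

The first lemma is due to Roche-Newton and Rudnev [10]. We include the known short proof by collinear triples (see [4, 9]).

**Lemma 2.** Let $X\subset\mathbb R$ be finite and nonempty, and let $r(x)=\#\{(x_1,x_2)\in X^2:x_1+x_2=x\}$. Then
$$\sum_{\xi\ne0}\Big(\sum_{x\neq0}r(x)r(\xi x)\Big)^2\ll|X|^6\log(2|X|).$$

*Proof.* The left side equals $\sum_{z\ne0}R(z)^2$, where $R(z)$ counts the solutions of $(x+y)(x'+y')=z$ in $X$. By Cauchy–Schwarz in $(y,y')$, this is at most $|X|^2$ times the number of solutions in $X$ of
$$(x_1+y)(x_2+y')=(x_3+y)(x_4+y').$$
This equation says that $(-y,-y')$, $(x_1,x_4)$ and $(x_3,x_2)$ are collinear points of $Y\times Y$, where $Y=X\cup(-X)$.

By Szemerédi–Trotter, for $2\le k\le|Y|$ there are $O(|Y|^4/k^3)$ lines containing at least $k$ points of $Y\times Y$. Summing dyadically, and adding $O(|Y|^4)$ for triples with a repeated point, gives $O(|Y|^4\log(2|Y|))$ collinear triples. ∎

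**Lemma 3.** Let $Y_1,\dots,Y_4$ be nonzero real random variables, each taking at most $N^6$ values, such that $Y_1/Y_2+1=Y_3/Y_4$. Then
$$H(Y_1,Y_2,Y_3,Y_4)\preceq\frac23\sum_{i=1}^4H(Y_i).$$

*Proof.* For finite sets $S_i\subset\mathbb R\setminus\{0\}$, let $J$ count the solutions of $y_1/y_2+1=y_3/y_4$ with $y_i\in S_i$. Put $u=|S_1||S_3|$ and $v=|S_2||S_4|$. We claim that
$$J\ll(uv)^{2/3}.\tag{1}$$
The solutions are incidences between the $u$ points $(y_1,y_3)$ and the $v$ distinct lines $x/y_2+1=y/y_4$. So Szemerédi–Trotter gives (1) when $u\le v^2$ and $v\le u^2$. Any three of the $y_i$ determine the fourth, so also $J\le\min\{v\sqrt u,\,u\sqrt v\}$. This gives (1) in the remaining cases.

Now list the values of $Y_i$ in order of decreasing probability, and let $K_i$ be the integer part of the logarithm of the rank of $Y_i$. A value of rank $\rho$ has probability at most $1/\rho$, so $\mathbb EK_i\le H(Y_i)$. Given $K_i$, the variable $Y_i$ takes at most $2^{K_i}$ values. Also $H(K_1,\dots,K_4)=O(\log\log N)$. Conditioning on the $K_i$ and applying (1) gives
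$$H(Y_1,\dots,Y_4)\preceq\frac23\sum_i\mathbb EK_i\le\frac23\sum_iH(Y_i).\qquad∎$$

## 3. Blocks of slopes

The *slope* of $p=(a,b)\in A\times A$ is $b/a$. For $B\subset A\times A$, its *fibre* over $\lambda$ is
$$B(\lambda)=\{a:(a,\lambda a)\in B\}.$$

For a nonnegative function $f$ on $\mathbb R^2$ supported on $A\times A$, define
$$r_f(\xi)=\sum_pf(p)f(\xi p),\qquad \|f\|=\Big(\sum_{\xi>0}r_f(\xi)^2\Big)^{1/4}.$$
Write $r_B$ and $\|B\|$ when $f=1_B$. Clearly $\|f\|$ is homogeneous and monotone in $f$.

Let $\circ$ denote either multiplication or division, and put
$$\Phi(f,g)(\lambda,\mu,z)=\sum_{a\circ b=z}f(a,\lambda a)\,g(b,\mu b).$$
Expanding the square and using $r_g(\xi)=r_g(1/\xi)$, we obtain for either operation
$$\|\Phi(f,g)\|_{\ell^2}^2=\sum_\xi r_f(\xi)r_g(\xi)\le\|f\|^2\|g\|^2.\tag{2}$$
Since $\Phi$ is bilinear and $\|\Phi(f,f)\|_{\ell^2}=\|f\|^2$, it follows that $\|f+g\|\le\|f\|+\|g\|$.

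**Definition.** Let $Z$ be a positive random variable taking at most $N^4$ values. A set $B\subset A\times A$ is *$(Z,h)$-stable* if
$$H(VZ)\le H(Z)+h$$
for every random variable $V$ that is independent of $Z$ and supported on a single fibre $B(\lambda)$.

Subsets of a $(Z,h)$-stable set are $(Z,h)$-stable.

**Lemma 4.** Suppose $B\subset A\times A$ has exactly $m\ge64$ nonempty fibres, each of size in $(\tau/2,\tau]$, and $|B+B|\le2^{-11}m^2\tau^2$.

**(a)** There is $B'\subset B$ with $|B'|\ge m\tau/16$ and $\|B'\|^4\lesssim m^8\tau^2$.

**(b)** If $B$ is $(Z,h)$-stable, then $3\log\tau\preceq\frac{23}2\log m+H(Z)+4h$.

*Proof.* **Step 1: additive quadruples.** Let $D\subset B$ with $|D|\ge m\tau/16$. We construct a family $\mathcal F(D)\subset D^4$ of at least $|D|^2/4$ quadruples $(p_1,p_2,p_3,p_4)$, where $p_i=(a_i,\lambda_ia_i)$, such that:

- (i) $p_1+p_2=p_3+p_4$;
- (ii) $\lambda_4\notin\{\lambda_1,\lambda_2,\lambda_3\}$;
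- (iii) a member of $\mathcal F(D)$ is determined by $(p_1,p_2)$, and also by $(p_3,p_4)$.

There are at least $|D|(|D|-\tau)/2\ge\frac38|D|^2$ unordered pairs of points of $D$ with distinct slopes. Group these pairs by their sum. Discard the groups containing only one pair. This removes at most $|B+B|\le|D|^2/8$ pairs.

Order each remaining group cyclically. For each pair $\{p_3,p_4\}$, let $\{p_1,p_2\}$ be its successor. Two distinct directions form a basis of $\mathbb R^2$, so two different pairs with the same sum have different sets of slopes. We can therefore label the points so that $\lambda_4\notin\{\lambda_1,\lambda_2\}$. Fixing one such labelling for each pair gives $\mathcal F(D)$.

Call $\sigma=(\lambda_1,\lambda_2,\lambda_4)$ the *type* of a quadruple. There are at most $m^3$ types; note that $\lambda_3$ is not part of the type. Apply the linear map $\pi_\sigma(a,b)=b-\lambda_4a$ to (i). This gives
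$$x_1+x_2=x_3,\qquad x_i=\pi_\sigma(p_i)=(\lambda_i-\lambda_4)a_i\neq0\quad(i=1,2,3).\tag{3}$$

**Step 2: proof of (a).** Let $f(p)$ count the members of $\mathcal F(B)$ with $p_3=p$. Then $\sum_pf(p)\ge|B|^2/4$, and $f\le|B|$ by (iii). Hence the set
$$B'=\{p:f(p)\ge|B|/8\}$$
has size at least $|B|/8\ge m\tau/16$.

Write $f=\sum_\sigma f_\sigma$ according to type. Fix $\sigma$, and let $r$ be the function of Lemma 2 for
$$X=(\lambda_1-\lambda_4)B(\lambda_1)\cup(\lambda_2-\lambda_4)B(\lambda_2),\qquad|X|\le2\tau.$$
By (iii), a quadruple of type $\sigma$ is determined by $(x_1,x_2)$. Thus (3) shows that
$$\sum_{p:\,\pi_\sigma(p)=x}f_\sigma(p)\le r(x),$$
and that this sum vanishes for $x=0$. Since $\pi_\sigma$ is linear, we get
$$r_{f_\sigma}(\xi)\le\sum_{x\ne0}r(x)r(\xi x).$$
Lemma 2 now gives $\|f_\sigma\|\lesssim\tau^{3/2}$. By the triangle inequality,
$$\|B'\|\le\frac8{|B|}\sum_\sigma\|f_\sigma\|\lesssim\frac{m^3\tau^{3/2}}{m\tau}=m^2\tau^{1/2}.$$

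**Step 3: proof of (b).** Choose a quadruple uniformly at random from $\mathcal F(B')$. By (iii), (2) and part (a), the collision probability of $(\lambda_1,\lambda_2,a_1/a_2)$ is at most
$$\frac{\|B'\|^4}{|\mathcal F(B')|^2}\lesssim\frac{m^4}{\tau^2}.$$
Since $H(\sigma)\le3\log m$, it follows that
$$H(a_1/a_2\mid\sigma)\ge H(\lambda_1,\lambda_2,a_1/a_2)-H(\sigma)\succeq2\log\tau-7\log m.\tag{4}$$

Take $Z$ and a copy $Z'$ of it, independent of each other and of the quadruple. Put
$$Y=(Y_1,Y_2,Y_3,Y_4)=(x_1Z,\ x_2Z,\ x_3Z',\ x_2Z').$$
By (3), $Y_1/Y_2+1=Y_3/Y_4$. Given $\sigma$, the vector $Y$ determines $a_1/a_2$. Given the whole quadruple, $Y$ has entropy $2H(Z)$. Therefore
$$H(Y\mid\sigma)\ge H(a_1/a_2\mid\sigma)+2H(Z).\tag{5}$$

Stability gives $H(Y_i\mid\sigma)\le H(Z)+h$ for $i=1,2,4$. Conditioning also on $\lambda_3$, which takes at most $m$ values, gives $H(Y_3\mid\sigma)\le H(Z)+h+\log m$. Apply Lemma 3 for each value of $\sigma$, average, and use (4) and (5):
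$$2\log\tau-7\log m+2H(Z)\preceq\frac23\big(4H(Z)+4h+\log m\big).$$
This rearranges to (b). ∎

Next we find such blocks inside any large subset of $A\times A$.

**Lemma 5.** There is an absolute constant $C_0$ such that the following holds. Let $B\subset A\times A$ with $|B|\ge C_0|Q|\log N$. Then there are $\tau\in[1,2N]$ and $B'\subset B$ such that $|B'|\gg|B|/\log N$, every fibre of $B'$ has size at most $\tau$, and, with
$$L=\frac{|Q|^2}{\tau|B'|},$$
we have:

**(a)** $\|B'\|^2\lesssim L^3|B'|$;

**(b)** $3\log\tau\preceq\frac{23}2\log L+H(Z)+4h$ for every $(Z,h)$ such that $B$ is $(Z,h)$-stable.

*Proof.* By dyadic pigeonholing there is $\tau\in[1,2N]$ such that the set
$$S=\{\lambda:\tau/2<|B(\lambda)|\le\tau\}$$
satisfies $|S|\tau\ge|B|/(2\log N)\ge C_0|Q|/2$. In particular $|S|\ge2$ if $C_0$ is large. Put $K=|Q|^2/(|S|\tau^2)$, so that $K\le4|S|/C_0^2$.

Add points of $B$ on two consecutive slopes of $S$. The resulting sums are distinct, lie in $Q\times Q$, and have slopes strictly between those two. Thus $|Q|^2\ge(|S|-1)\tau^2/4$, and $K\ge1/8$.

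Let $m=\lceil2^{13}K\rceil$. Then $m\ll K$, and $64\le m\le|S|$ if $C_0$ is large. Form $\lfloor|S|/m\rfloor\ge|S|/(2m)$ disjoint blocks, each consisting of $m$ consecutive elements of $S$. For a block $J$, let $B_J$ be the set of points of $B$ with slope in $J$.

The slopes of points of $B_J+B_J$ lie in the convex hull of $J$. So these sumsets are disjoint subsets of $Q\times Q$, and at least half of the blocks satisfy
$$|B_J+B_J|\le\frac{4m|Q|^2}{|S|}=4mK\tau^2\le2^{-11}m^2\tau^2.$$
Apply Lemma 4(a) to each such block, and let $B'$ be the union of the resulting sets $B_J'$. Then
$$|S|\tau/64\le|B'|\le|S|\tau.$$
Hence $|B'|\gg|B|/\log N$ and $m\ll K\le L$.

Dilations preserve slopes, so $r_{B'}=\sum_Jr_{B'_J}$. By the triangle inequality in $\ell^2$,
$$\|B'\|^2\le\sum_J\|B_J'\|^2\lesssim\frac{|S|}m\,m^4\tau\ll L^3|B'|.$$
This proves (a). Part (b) follows from Lemma 4(b), applied to any one of the chosen blocks. ∎

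## 4. A random slope

Let $\varepsilon=1$ if $\Pi=AA$, and $\varepsilon=-1$ if $\Pi=A/A$. From now on $x\circ y=xy^\varepsilon$. We will use the identities
$$x\circ y=(y\circ x)^\varepsilon,\qquad(x\circ y)\circ z=\big(y\circ(x\circ z)\big)^\varepsilon.\tag{6}$$

Let $U,W$ be independent and uniform on $A$. Let $(U',W')$ be a conditionally independent copy of $(U,W)$ given $U\circ W$. Thus $U',W'$ are also independent and uniform on $A$, and $U'\circ W'=U\circ W$. Define a random point of $A\times A$ and its slope by
$$\mathbf p=(U,U'),\qquad\Lambda=U'/U=(W/W')^\varepsilon.$$

Let $(\mathbf p_*,U_*,\Lambda_*)$ be an independent copy of $(\mathbf p,U,\Lambda)$. Let $X_1,\dots,X_5$ be uniform on $A$, independent of each other and of everything above. Put $Z_1=X_1$ and $Z_{k+1}=X_{k+1}\circ Z_k$. Define
$$n=\log N,\qquad q=\log|Q|,\qquad t=H(U\mid\Lambda),$$
$$\alpha_k=H(Z_k),\qquad\beta_k=H(U\circ Z_k\mid\Lambda),\qquad\gamma=H(U\circ U_*\mid\Lambda,\Lambda_*),$$
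$$\delta=t+\alpha_2-2n,\qquad\ell=2q-H(\Lambda)-2t.$$
Informally, if $\varepsilon=1$ and $P,P_*$ are independent random fibres, then $t,\alpha_k,\beta_k,\gamma$ are the logarithmic sizes of $P$, $A^k$, $PA^k$, $PP_*$. The number $\ell$ measures the slack in Solymosi's inequality.

We have $\alpha_2\le\log|\Pi|$. Since conditioning does not increase entropy,
$$\beta_k\le\alpha_{k+1}.\tag{7}$$
By conditional independence,
$$H(\Lambda,U,W)=H(U,W,U',W')=4n-\alpha_2.\tag{8}$$
The pairs $(W,W')$ and $(U,U')$ have the same law, so $H(W\mid\Lambda)=t$. Hence (8) gives $H(\Lambda)+2t\ge4n-\alpha_2$, that is,
$$\ell\le2q-4n+\alpha_2.\tag{9}$$

### 4.1. The multiplicative inequalities

**Lemma 6.** If $Z$ is a positive random variable independent of $(U,W,U',W')$, then
$$H\big((U\circ W)\circ Z\big)+H(U\circ Z\mid\Lambda)\le2H(U\circ Z)+\delta.$$

*Proof.* Put $R=(U\circ W)\circ Z=(U'\circ W')\circ Z$. Since $U',W',Z$ are independent, $H(R\mid W')=H(U\circ Z)$. Also $R$ is a function of the two independent variables $W$ and $U\circ Z$. By data processing,
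$$
\begin{aligned}
H(R)-H(U\circ Z)=I(W';R)&\le I(W';\,W,U\circ Z)\\
&=2n+H(U\circ Z)-H(W,W',U\circ Z).
\end{aligned}
$$
The pairs $(W,W')$ and $(W,\Lambda)$ determine each other. So
$$
\begin{aligned}
H(W,W',U\circ Z)&=H(\Lambda)+H(U\circ Z\mid\Lambda)+H(W\mid\Lambda,U\circ Z)\\
&\ge H(\Lambda)+H(U\circ Z\mid\Lambda)+H(W\mid\Lambda,U,Z)\\
&=H(U\circ Z\mid\Lambda)+4n-\alpha_2-t,
\end{aligned}
$$
where the last line uses the independence of $Z$ and (8). Combining the two displays proves the lemma. ∎

Taking $Z=Z_k$ and using (6) gives
$$\alpha_{k+2}+\beta_k\le2\alpha_{k+1}+\delta\qquad(k=1,2,3).\tag{10}$$
Now take $Z$ to be $U_*$ conditioned on a value of $\Lambda_*$. Averaging over that value and using (6) gives
$$\beta_2+\gamma\le2\beta_1+\delta.\tag{11}$$

### 4.2. The inequalities coming from the sumset

**Lemma 7.** Suppose that $|Q||\Pi|\le N^{2.9}$. Then
$$3t-\tfrac{23}2\ell\preceq4\beta_k-3\alpha_k\qquad(k=2,3,4),\tag{12}$$
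and
$$2t-6\ell\preceq\gamma.\tag{13}$$

*Proof.* We split the support of $\mathbf p$ into a few pieces using Lemma 5, and then average over the pieces.

**Step 1: the law of $\mathbf p$.** Let $\rho(z)\le N$ count the pairs $(a,b)\in A^2$ with $a\circ b=z$. A possible value of $(U,W,U',W')$ with $U\circ W=z$ has probability $1/(N^2\rho(z))$. So every point in the support of $\mathbf p$ has probability at least $N^{-3}$.

The event $\rho(U\circ W)<N^2/(|\Pi|\log N)$ has probability at most $1/\log N$. Outside this event, each quadruple has probability at most $|\Pi|(\log N)/N^4$. Each value of $\mathbf p$ comes from at most $N$ quadruples. Hence, for every $D\subset A\times A$,
$$\mathbb P(\mathbf p\in D)\le\frac1{\log N}+\frac{|D||\Pi|\log N}{N^3}.\tag{14}$$

**Step 2: stability.** Fix $k\in\{2,3,4\}$ and put $Z=Z_k^\varepsilon$. Thus $UZ=U\circ Z_k$ and $H(Z)=\alpha_k$. Let $\nu_\lambda$ be the law of $UZ$ given $\Lambda=\lambda$. For $p=(a,\lambda a)$ in the support of $\mathbf p$, define
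$$h_k(p)=\sum_z\mathbb P(Z=z)\log\frac{\mathbb P(Z=z)}{\nu_\lambda(az)}.$$
Gibbs' inequality gives $h_k\ge0$. Since $\nu_\lambda(az)\ge N^{-3}\,\mathbb P(Z=z)$, we have $h_k\le3\log N$. Directly from the definition,
$$\mathbb E\,h_k(\mathbf p)=\beta_k-\alpha_k.\tag{15}$$

Any subset of the support on which $h_k\le h$ is $(Z,h)$-stable. Indeed, let $V$ be independent of $Z$ and supported on the fibre of this subset over $\lambda$. Then Gibbs' inequality gives
$$H(VZ)\le\mathbb E\log\frac1{\nu_\lambda(VZ)}=H(Z)+\mathbb E\,h_k(V,\lambda V)\le H(Z)+h.$$

**Step 3: the partition.** Split the support of $\mathbf p$ into $O(\log^4N)$ classes according to the integer parts of
$$-\log\mathbb P(\mathbf p=p),\quad h_2(p),\quad h_3(p),\quad h_4(p).$$
In each class, repeatedly apply Lemma 5 to the remaining points and remove the subset it supplies, until fewer than $C_0|Q|\log N$ points remain. Each step removes a proportion $\gg1/\log N$ of the remaining points, so there are $O(\log^2N)$ steps per class.

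We obtain disjoint pieces $B_1,\dots,B_s$, where $s=O(\log^6N)$, with parameters $\tau_j$ and $L_j=|Q|^2/(\tau_j|B_j|)$. The set $B_0$ of all leftover points has size $O(|Q|\log^5N)$. If it is nonempty, put $\tau_0=N$ and define $L_0$ by the same formula.

Let $T$ be the index of the piece containing $\mathbf p$. Then $H(T)=O(\log\log N)$. By (14) and the hypothesis of the lemma,
$$\mathbb P(T=0)\ll1/\log N.\tag{16}$$
All the numbers $\log\tau_j$, $\log|B_j|$ and $|\log L_j|$ are $O(\log N)$. Since the fibres of $B_j$ have size at most $\tau_j$,
$$\mathbb E\log\tau_T\ge H(U\mid\Lambda,T)\succeq t,\qquad
\mathbb E\log|B_T|\ge H(\mathbf p\mid T)\succeq H(\Lambda)+t.\tag{17}$$
Consequently,
$$\mathbb E\log L_T\preceq\ell.\tag{18}$$

**Step 4: proof of (12).** Let $j\ge1$ and $p\in B_j$. By Step 2, the class containing $p$ is $(Z_k^\varepsilon,h_k(p)+1)$-stable. So Lemma 5(b) gives
$$3\log\tau_j\preceq\tfrac{23}2\log L_j+\alpha_k+4h_k(p).$$
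For $j=0$ this holds trivially with an extra error $O(\log N)$. By (16), that error contributes $O(1)$ on average. Taking expectations and using (15), (17) and (18), we get
$$3t\preceq\tfrac{23}2\ell+\alpha_k+4(\beta_k-\alpha_k),$$
which is (12).

**Step 5: proof of (13).** Let $T_*$ be the index of the piece containing $\mathbf p_*$. Condition on $T=i$ and $T_*=j$, where $i,j\ge1$. The points $\mathbf p$ and $\mathbf p_*$ remain independent. By the definition of the classes, they take each value with probability at most $2/|B_i|$ and $2/|B_j|$ respectively.

By (2) and Lemma 5(a), the conditional collision probability of $(\Lambda,\Lambda_*,U\circ U_*)$ is at most
$$\frac{16\|B_i\|^2\|B_j\|^2}{|B_i|^2|B_j|^2}\lesssim\frac{L_i^3L_j^3}{|B_i||B_j|}.$$
Therefore
$$H(\Lambda,\Lambda_*,U\circ U_*\mid T=i,T_*=j)\succeq\log(|B_i||B_j|)-3\log(L_iL_j).$$
As in Step 4, the cases $i=0$ or $j=0$ contribute an average error $O(1)$. Averaging and using (17) and (18), we obtain
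$$2H(\Lambda)+\gamma=H(\Lambda,\Lambda_*,U\circ U_*)\succeq2H(\Lambda)+2t-6\ell,$$
which is (13). ∎

## 5. Proof of Theorem 1

Suppose first that $|Q||\Pi|>N^{2.9}$. Since $|Q|\ge N$,
$$|Q|^{1596}|\Pi|^{1113}=|Q|^{483}(|Q||\Pi|)^{1113}>N^{3710},$$
and the theorem holds. So we may assume that Lemma 7 applies.

Put $\theta=3t-\frac{23}2\ell$. Add the following inequalities with the indicated weights.

| Weight | Inequality | Source |
|---:|---|---|
| 41 | $\beta_2+\gamma\le2\beta_1+\delta$ | (11) |
| 82 | $\alpha_3+\beta_1\le2\alpha_2+\delta$ | (10) |
| 59 | $\alpha_4+\beta_2\le2\alpha_3+\delta$ | (10) |
| 44 | $\alpha_5+\beta_3\le2\alpha_4+\delta$ | (10) |
| 4 | $\beta_3\le\alpha_4$ | (7) |
| 44 | $\beta_4\le\alpha_5$ | (7) |
| 25 | $\theta+3\alpha_2\preceq4\beta_2$ | (12) |
| 12 | $\theta+3\alpha_3\preceq4\beta_3$ | (12) |
| 11 | $\theta+3\alpha_4\preceq4\beta_4$ | (12) |

On each side, the total coefficients of $\beta_1,\beta_2,\beta_3,\beta_4$ are $82,100,48,44$, and those of $\alpha_3,\alpha_4,\alpha_5$ are $118,92,44$. These terms cancel, leaving
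$$48\theta+41\gamma\preceq89\alpha_2+226\delta.$$
Substitute (13) and the definitions of $\theta$ and $\delta$:
$$226t-798\ell\preceq226t+315\alpha_2-452n.$$
The terms in $t$ cancel. By (9),
$$452n\preceq315\alpha_2+798(2q-4n+\alpha_2),$$
and therefore
$$3644\,n\preceq1596\,q+1113\,\alpha_2\le1596\log|A+A|+1113\log|\Pi|.$$
Exponentiating gives the first assertion. The second follows because $1596+1113=2709$ and
$$\frac{3644}{2709}=\frac43+\frac{32}{2709}.\qquad∎$$
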